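# The field of reals is not ω-tree-automatic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no infinite ring without zero divisors is interpretable in the monadic second-order theory of the binary tree, even with arbitrary parameters and quotients. In particular, the field of reals is not ω-tree-automatic, which answers a question going back to Rabin. We also prove that no such ring has a presentation by automata over any linear order, with any oracle. Both results hold for nonabelian free groups and non-cyclic torsion-free hyperbolic groups as well. The main tool is an algebraic lemma: when suitably chosen codes are cut into pieces and recombined, the resulting element is selected by an ultrafilter on the pieces.

## 1. Introduction

### Presentations

An *algebra* is a set $R$ with finitely many binary operations. A *domain* is a ring without zero divisors, not necessarily commutative or unital.

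A *word* on a set $T$ is a map from $T$ to a fixed finite alphabet $\Sigma$. A *presentation* of $R$ over $T$ is a partial surjection $\nu:\Sigma^T\rightharpoonup R$. The words on which $\nu$ is defined are *codes*. The *relations* of the presentation are the following relations on codes, with one $G_*$ for each operation $*$:
$$G_==\{(c,c'):\nu c=\nu c'\},\qquad G_*=\{(c,c',c''):\nu c*\nu c'=\nu c''\}.$$

If $T$ is a relational structure, the presentation is *monadic* when these relations are definable in monadic second-order logic (MSO). Words are read as tuples of subsets, and finitely many arbitrary subsets of $T$ may be used as parameters.

By Rabin's theorem [18], the ω-tree-automatic presentations are the parameter-free monadic presentations over the infinite binary tree, that is, the interpretations in S2S. They include presentations by finite words, ω-words and finite trees.

If $L$ is a linear order, a presentation over $L$ is *$L$-oracle-automatic* when its relations are recognised by automata of Bruyère and Carton [4] that also read a fixed word, the oracle. This model was introduced by Kartzow and Schlicht [12]. Their presentations are injective, and their results concern scattered orders and codes of finite support. We impose none of these restrictions.

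### Previous results

Automata explain the decidability of Presburger arithmetic, Skolem arithmetic and real addition. The question whether they also explain Tarski's theorem on the real field goes back to Rabin [18]; see [1]. To my knowledge, the best previous results are these.

- Khoussainov, Nies, Rubin and Stephan [13] proved that no infinite integral domain is word-automatic.
- Abu Zaid, Grädel and Kaiser [1] proved that the real field is not ω-word-automatic. With Pakusa [2], they extended this to all infinite integral domains. See [3] for presentations with advice.
- Kartzow [11] excluded infinite integral domains for finite-support words over ordinals below $\omega_1+\omega^\omega$.

Kartzow [11] records two cases as open for the real field. One is infinite trees, which he calls "the last classical candidate". The other is words of infinite support over ordinals $\alpha\ge\omega^2$.

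The growth arguments used for words do not transfer to trees. For example, ω-word-automatic structures have no pairing function [2], whereas $(X,Y)\mapsto X0\cup Y1$ is a definable pairing function on subsets of the binary tree. The technique of Colcombet and Löding [5] does apply to trees, but requires finite sets as codes.

For groups, Oliver and Thomas [17] proved that a finitely generated group is word-automatic exactly when it is virtually abelian.

### The new result

A group is *CSA* if each maximal abelian subgroup $A$ is malnormal, meaning that $A\cap g^{-1}Ag=1$ for $g\notin A$. Free groups and torsion-free hyperbolic groups are CSA [15]. A linear order is *short* if it contains no copy of $\omega_1$ or its reverse.

**Theorem 1.** *Let $R$ be an infinite domain or an infinite nonabelian CSA group.*

**(A)** *$R$ has no monadic presentation over the binary tree.*

**(B)** *$R$ has no $L$-oracle-automatic presentation, for any linear order $L$.*

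**(C)** *$R$ has no monadic presentation over a short linear order. Over an arbitrary linear order, it has no monadic presentation that is injective or whose codes all have finite support.*

*In each case the formulas or automata alone determine a finite bound on the size of any domain they present. The bound does not depend on the order, the parameters or the oracle.*

Parts (A) and (B) settle both cases left open in [11]. Part (A) shows that S2S interprets no real closed, algebraically closed, $p$-adic or pseudofinite field, and no structure that first-order interprets one. The uniform bound shows that a fixed tuple of tree automata with varying advice presents only finitely many finite fields.

The restrictions in (C) reflect a known obstacle. Relative to a weakly compact cardinal, it is consistent that the monadic theory of $\omega_2$ interprets its full second-order theory [7]; see also the introduction of [14]. Our proofs are in ZFC.

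### Method

Section 2 proves the algebraic lemma, which is the main new idea. Section 3 uses it to show that a cut across which only bounded information passes has a "small" side. The presentation must then concentrate at a limit, and a second use of the lemma rules this out.

The strategy of locating an interpretation by small and large segments comes from Gurevich and Shelah's work on Peano arithmetic [8]. Shuffling along closed unbounded sets is used in [14], and shuffling along Ramsey factorisations in [10].

## 2. The ultrafilter lemma

From now on, $R$ is a domain, possibly finite, or an infinite nonabelian CSA group.

Let $\Omega\subseteq R$ be finite, let $\chi$ be a colouring of $\Omega^3$, and let $J$ be a nonempty set. Operations on vectors in $R^J$ are taken coordinatewise. A triple $(\mathbf a,\mathbf b,\mathbf c)$ of vectors in $\Omega^J$ is *uniform* if $\chi(a_j,b_j,c_j)$ does not depend on $j$.

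A *$\chi$-mixer* on $J$ is a partial map $f:\Omega^J\rightharpoonup R$ satisfying two conditions.

- **(M1)** For each $a\in\Omega$, the constant vector with value $a$ is mapped to $a$.
- **(M2)** If $(\mathbf a,\mathbf b,\mathbf c)$ is uniform and $\mathbf a*\mathbf b=\mathbf c$ for an operation $*$, then $f$ is defined on all three vectors and $f(\mathbf a)*f(\mathbf b)=f(\mathbf c)$.

For an ultrafilter $\mathcal U$ on $J$, write $\lim_{\mathcal U}\mathbf a$ for the value that $\mathbf a\in\Omega^J$ takes on a set in $\mathcal U$.

**Lemma 2.** *For all $k,h$ there is a number $H=H(k,h)$, independent of $R$, with the following property. Let $X,Y\subseteq R$ have size $H$. Then there is a finite set $\Omega$ with $X\cup Y\subseteq\Omega\subseteq R$ such that, for every $k$-colouring $\chi$ of $\Omega^3$, there are $h$-element sets $X'\subseteq X$ and $Y'\subseteq Y$ satisfying:*

*For every $\chi$-mixer $f$, on any set $J$, there is an ultrafilter $\mathcal U$ on $J$ with*
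$$f(\mathbf a)=\lim\nolimits_{\mathcal U}\mathbf a\qquad\text{for all }\mathbf a\in (X')^J\cup(Y')^J.$$

**Proof.** We may assume $h\ge3$. We first choose an associative operation $\circ$, a term $\tau(x,y,z)$ and a set $Z\subseteq R$ of size $H$.

If $R$ is a domain, let $\circ$ be addition, let $\tau=xy$, and let $Z=X$.

If $R$ is a group, let $\circ$ be its operation and let $\tau=xzy$. Choose $Z$ so that no three of its elements lie in a left coset of an abelian subgroup.

To see that this is possible, note that the centraliser $C(v)$ of an element $v\ne1$ of a CSA group is maximal abelian. It is a proper malnormal subgroup of an infinite group, so it has infinite index. By Neumann's lemma [16], finitely many cosets of subgroups of infinite index cannot cover a group. We can therefore choose $Z$ one element at a time, avoiding the cosets $zC(z^{-1}z')$ for distinct elements $z,z'$ already chosen.

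*Step 1: a homogeneous box.* Put $n=k+2$. For
$$w=(x_m,y_m,z_m)_{1\le m\le n}\in(X\times Y\times Z)^n,$$
define
$$t_m=\tau(x_m,y_m,z_m),\qquad p_m=t_1\circ\dots\circ t_m,$$
and, for $m<n$, define $q_m=t_{m+1}\circ\dots\circ t_n$.

Let $e_1(w),\dots,e_r(w)$ list, in a fixed order, the entries of $w$, the values of all subterms of the $t_m$, and all the $p_m$ and $q_m$. The length $r$ is bounded in terms of $k$. Let $\Omega$ consist of all these values, for all $w$.

Given $\chi$, colour $w$ by the table
$$\big(\chi(e_a(w),e_b(w),e_c(w))\big)_{a,b,c\le r}.$$
There are at most $k^{r^3}$ tables. The product Ramsey theorem [6] says that, for a fixed number of factors and colours, every colouring of a product of sufficiently large finite sets is constant on a product of $h$-element subsets. So, for $H$ large enough in terms of $k$ and $h$, the table is constant on a box
$$\prod_{m=1}^n X_m\times Y_m\times Z_m$$
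whose sides have size $h$.

There are $k+1$ indices $m<n$. Hence there are $i<l<n$ such that $(p_i,q_i,p_n)$ and $(p_l,q_l,p_n)$ have the same colour throughout the box. Put $X'=X_l$, $Y'=Y_l$ and $Z'=Z_l$.

*Step 2: two computations of one value.* Let $f$ be a $\chi$-mixer on $J$ and let $S\subseteq J$. Fix a point $w$ of the box, and put $\alpha=p_{l-1}(w)$ and $\beta=q_l(w)$.

Take $z\in Z'$, $\mathbf a\in(X')^J$ and $\mathbf b\in(Y')^J$. For $j\in J$, let $w^j$ be $w$ with its $l$-th triple replaced by $(a_j,b_j,z)$. Write $\mathbf p_m=(p_m(w^j))_{j\in J}$, and define $\mathbf q_m$ similarly.

All $w^j$ lie in the box. Thus every step in the computation of $\mathbf p_n$, first of the terms $t_m$ and then of their partial products, is a uniform triple. By (M1) and (M2), the values $f(\mathbf a)$ and $f(\mathbf b)$ are defined, and
$$f(\mathbf p_n)=\alpha\circ\tau(f(\mathbf a),f(\mathbf b),z)\circ\beta.$$

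Now let $(\mathbf p,\mathbf q)$ agree with $(\mathbf p_i,\mathbf q_i)$ on $S$ and with $(\mathbf p_l,\mathbf q_l)$ off $S$. By associativity, $\mathbf p\circ\mathbf q=\mathbf p_n$. This triple is uniform by the choice of $i$ and $l$. Therefore
$$\alpha\circ\tau(f(\mathbf a),f(\mathbf b),z)\circ\beta=f(\mathbf p)\circ f(\mathbf q).\tag{1}$$

Neither $p_i$ nor $q_l$ involves the $l$-th triple. So, for fixed $z$, the vector $\mathbf p$ depends only on the coordinates of $\mathbf a,\mathbf b$ outside $S$, and $\mathbf q$ depends only on their coordinates in $S$.

*Step 3: a dichotomy.* Suppose that $\mathbf a^0,\mathbf a^1\in(X')^J$ agree off $S$, and that $\mathbf b^0,\mathbf b^1\in(Y')^J$ agree on $S$. We claim that
$$f(\mathbf a^0)=f(\mathbf a^1)\quad\text{or}\quad f(\mathbf b^0)=f(\mathbf b^1).\tag{2}$$
By Step 2, for each $z\in Z'$ there are $P_0,P_1,Q_0,Q_1\in R$ with
$$\alpha\circ\tau(f(\mathbf a^s),f(\mathbf b^t),z)\circ\beta=P_t\circ Q_s\qquad(s,t\in\{0,1\}).$$

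In a domain, the alternating sum of these four equations is
$$\big(f(\mathbf a^0)-f(\mathbf a^1)\big)\big(f(\mathbf b^0)-f(\mathbf b^1)\big)=0.$$
This proves (2).

In a group, put $u=f(\mathbf a^0)^{-1}f(\mathbf a^1)$ and $v=f(\mathbf b^0)f(\mathbf b^1)^{-1}$. For both values of $t$, the equations give
$$\beta^{-1}f(\mathbf b^t)^{-1}(z^{-1}uz)f(\mathbf b^t)\beta=Q_0^{-1}Q_1.$$
Hence $z^{-1}uz\in C(v)$ for every $z\in Z'$. If both $u$ and $v$ were nontrivial, malnormality would give $z^{-1}z'\in C(v)$ for all $z,z'\in Z'$. This contradicts the choice of $Z$, so (2) holds.

*Step 4: the ultrafilter.* Let $\mathcal I_X$ consist of the sets $S\subseteq J$ such that $f$ takes equal values on any two vectors of $(X')^J$ agreeing off $S$. This family is closed under subsets and finite unions. By (M1), it is a proper ideal. Define $\mathcal I_Y$ in the same way from $Y'$.

By (2), every $S$ satisfies $S\in\mathcal I_X$ or $J\setminus S\in\mathcal I_Y$. If $S\in\mathcal I_Y$, then $J\setminus S\notin\mathcal I_Y$, so $S\in\mathcal I_X$. If $S\in\mathcal I_X$, then $J\setminus S\notin\mathcal I_X$, so $S\in\mathcal I_Y$. Thus the two ideals are equal, and they are maximal.

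Let $\mathcal U$ be the dual ultrafilter. Any vector $\mathbf a$ in $(X')^J$ or $(Y')^J$ differs from the constant vector $\lim_{\mathcal U}\mathbf a$ only on a set in the ideal. Now apply (M1). ∎

## 3. Finite partitions

Fix a presentation $\nu$ of $R$ over $T$. In the next definition, regard $G_=$ as a ternary relation that ignores its last argument.

A set $W\subseteq T$ has *width at most $k$* if the triples of words on $W$ can be coloured with $k$ colours so that the following holds. Membership of a triple in each relation of the presentation is unchanged when its restriction to $W$ is replaced by a triple of the same colour.

A set $W$ is *$N$-small* if every family of codes agreeing off $W$ takes at most $N$ values under $\nu$. Subsets of $N$-small sets are $N$-small. If $N\ge|\Sigma|$, every set with at most one point is $N$-small.

Suppose we have chosen a code $\hat a$ for each $a$ in a finite set $\Omega\subseteq R$, and a partition $(B_j)_{j\in J}$ of $T$. The *patching map* sends $\mathbf a\in\Omega^J$ to the value of the word that agrees with $\hat a_j$ on $B_j$ for every $j$, provided this word is a code. It always satisfies (M1). We will repeatedly use the following observation.

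> **(O)** Suppose the patching map equals $\lim_{\mathcal U}$ on $(X')^J$, where $|X'|>N$. If $S\in\mathcal U$, then $\bigcup_{j\in S}B_j$ is not $N$-small.

Indeed, fix $a_0\in X'$. For each $a\in X'$, the word equal to $\hat a$ on this union and to $\hat a_0$ elsewhere is a code of $a$.

**Lemma 3.** *Given $k$ and $\Sigma$, there are $N\ge|\Sigma|$ and $H_0$ such that the following hold for every presentation of $R$.*

*(a) If $W$ has width at most $k$, then $W$ or $T\setminus W$ is $N$-small.*

*(b) If $|R|\ge H_0$ and $T$ is partitioned into at most four sets of width at most $k$, then one of these sets is not $N$-small.*

**Proof.** (a) Let $H=H(k,2)$ and $N=\max(2H,|\Sigma|)$. Suppose neither side is $N$-small. Then there are disjoint $H$-element sets $X,Y\subseteq R$ such that the elements of $X$ have codes agreeing off $W$, and those of $Y$ have codes agreeing on $W$.

Take $\Omega$ from Lemma 2. Use these codes for $X\cup Y$ and arbitrary codes for the rest of $\Omega$. Colour a triple in $\Omega^3$ by the colour of its codes on $W$.

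By the definition of width, the patching map $f$ for the partition $(W,T\setminus W)$ is a mixer. It satisfies $f(x,x')=x$ on $X^2$ and $f(y,y')=y'$ on $Y^2$. The ultrafilter of Lemma 2 would therefore be concentrated at both indices, which is impossible.

(b) Let $H_0=H(k^4,N+1)$. Apply Lemma 2 with $X=Y$ any set of this size, and choose codes for $\Omega$. Colour a triple by the tuple of its colours on the parts. Replacing the parts one at a time shows that the patching map is a mixer. Its ultrafilter is principal, so (O) gives the claim. ∎

## 4. Countable limits

Consider structures in a finite relational signature containing a binary symbol $\prec$. The *sum* of a finite or ω-sequence of structures is their disjoint union, where in addition $s\prec t$ whenever $s$ belongs to an earlier summand than $t$.

The *$m$-type* of a structure, possibly expanded by words, is its MSO theory up to quantifier rank $m$. For a fixed signature there are finitely many $m$-types. We use the composition theorem [19]: *the $m$-type of a sum is determined by the sequence of $m$-types of its summands.*

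In particular, for a monadic presentation over a sum, the width of each summand is bounded in terms of the formulas. The same applies to a structure defined from a sum by fixed quantifier-free formulas, since the formulas of the presentation can be translated.

**Lemma 4.** *Given the formulas of a monadic presentation and $N\ge1$, there is $H_1$ with the following property. If the formulas present $R$ over $T_0+T_1+\cdots$, and every $T_0\cup\dots\cup T_i$ is $N$-small, then $|R|<H_1$.*

**Proof.** Let $m$ bound the quantifier ranks of the formulas. Let $k$ be the number of $m$-types of structures expanded by three words, and put $H_1=H(k,N+1)$.

Suppose $|R|\ge H_1$. Take $X=Y$ of size $H_1$ and obtain $\Omega$ from Lemma 2. Choose codes for $\Omega$, and expand the structure by all of them.

By Ramsey's theorem, there are $i_0<i_1<\cdots$ such that all expanded sums $T_{i_s}+\dots+T_{i_t-1}$ with $s<t$ have the same $m$-type. Put
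$$U=T_0+\dots+T_{i_1-1},\qquad V_j=T_{i_{j+1}}+\dots+T_{i_{j+2}-1}\quad(j<\omega).$$
All $V_j$ have the same expanded type, and $U+V_0$ has the same expanded type as $U$.

Colour $(a,b,c)\in\Omega^3$ by the $m$-type of $(V_0,\hat a,\hat b,\hat c)$. Consider the patching map for the partition $U,V_0,V_1,\dots$. When we patch a uniform triple of vectors, the result has, on every part, the same type as the triple of codes used on $U$. By composition, it satisfies the same relations as that triple. So the patching map is a mixer.

Take $X'$ and $\mathcal U$ from Lemma 2. By (O), $\mathcal U$ is not concentrated on the index of $U$. Hence it contains exactly one of the sets of even and of odd indices $j$.

Choose distinct $a,b\in X'$. Let $c_0$ equal $\hat b$ on the even blocks $V_j$ and $\hat a$ elsewhere. Let $c_1$ equal $\hat b$ on the odd blocks and $\hat a$ elsewhere. Exactly one of $c_0,c_1$ is a code of $a$.

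Let $s,e,g$ be the $m$-types of $(U,\hat a,\hat a)$, $(V_0,\hat a,\hat a)$ and $(V_0,\hat a,\hat b)$. The pairs $(\hat a,c_0)$ and $(\hat a,c_1)$ have types
$$s+g+e+g+e+\cdots\qquad\text{and}\qquad s+e+g+e+g+\cdots.$$
These are equal because $s+e=s$. So both pairs or neither pair lie in $G_=$, a contradiction. ∎

## 5. The binary tree: proof of (A)

View $T=\{0,1\}^*$ as a structure with the prefix order $\sqsubseteq$, a predicate for right children, and the parameters. Let $C_v=\{t:v\sqsubseteq t\}$.

The tree is defined from the sum $(T\setminus C_v)+C_v$ as follows. Mark the proper ancestors of $v$ by a predicate $M$, and let $\prec$ be empty inside each summand. The prefix order of $T$ is then
$$s\sqsubseteq t\ \lor\ (M(s)\land s\prec t).\tag{3}$$
So all cones $C_v$, their complements, and all singletons have width at most some $k$ depending only on the formulas. Take $N$ and $H_0$ from Lemma 3, and suppose $|R|\ge H_0$.

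We construct a branch $v_0,v_1,\dots$ such that every $T\setminus C_{v_i}$ is $N$-small. Let $v_0$ be the root. Given $v=v_i$, apply Lemma 3(b) to the partition
$$T\setminus C_v,\qquad\{v\},\qquad C_{v0},\qquad C_{v1}.$$
The first two sets are $N$-small, so one of the two cones is not. Let $v_{i+1}$ be its root. By Lemma 3(a), its complement is $N$-small.

Put $T_i=C_{v_i}\setminus C_{v_{i+1}}$ and let $M$ mark the branch. Formula (3) defines the tree from $T_0+T_1+\cdots$. Each union $T_0\cup\dots\cup T_i=T\setminus C_{v_{i+1}}$ is $N$-small, so Lemma 4 gives $|R|<H_1$.

Thus $|R|<\max(H_0,H_1)$ in every case, and this bound depends only on the formulas. ∎

## 6. Linear orders: proof of (C)

**Lemma 5.** *Given the formulas of a monadic presentation, there are $N$ and $H_2$ with the following property. Suppose they present $R$ over a linear order $T$, and $|R|\ge H_2$. Then, after possibly reversing $T$, there is an initial segment $A$ of uncountable cofinality such that*
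$$W_a=\{t:t\le a\}\cup(T\setminus A)$$
*is $N$-small for every $a\in A$.*

**Proof.** By composition, all intervals have width at most some $k$ depending only on the formulas. Take $N$ and $H_0$ from Lemma 3 and assume $|R|\ge H_0$. We write "small" for "$N$-small".

Let $A$ be the union of the small initial segments and $A'$ the union of the small final segments. They are disjoint, since otherwise $T$ could be partitioned into two small intervals.

At most one point lies outside $A\cup A'$. Indeed, if $s<t$ and $s\notin A$, then $(-\infty,s]$ is not small. Hence $(s,\infty)$ is small and $t\in A'$.

By Lemma 3(b), one of $A,A'$ is not small. After reversing the order if necessary, assume it is $A$. Then $A$ is nonempty and has no greatest element, and $T\setminus A$ is small.

For $a\in A$, the interval $\{t\in A:t>a\}$ is not small by Lemma 3(b), since the intervals on both sides of it are small. Its complement $W_a$ is therefore small.

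Suppose that $A$ has a cofinal sequence $a_0<a_1<\cdots$. Put $T_0=W_{a_0}$ and $T_{i+1}=(a_i,a_{i+1}]$, each with its induced order as $\prec$. Mark $T\setminus A$ by $M$. The order of $T$ is defined in the sum of the $T_i$ by
$$(\neg M(s)\land M(t))\ \lor\ \big((M(s)\leftrightarrow M(t))\land s\prec t\big).$$
Lemma 4 now bounds $|R|$. Choose $H_2$ above $H_0$ and above this bound for both orientations. ∎

**Proof of (C).** Suppose $|R|\ge H_2$, and take $A$ from Lemma 5. Its existence shows that $T$ is not short.

The sets $W_a$ increase and cover $T$. If all codes have finite support, any finitely many codes agree off some $W_a$. Hence $|R|\le N$.

Finally, suppose that $\nu$ is injective. Each $W_a$ is a union of two disjoint intervals, so it has width at most $k^2$. Any $k^2N+1$ distinct codes have distinct restrictions to some $W_a$. For $N+1$ of them, the triples $(c,c,c)$ have the same colour on $W_a$. Substituting their restrictions into one of these codes gives $N+1$ distinct codes agreeing off $W_a$. This contradicts smallness, so $|R|\le k^2N$. ∎

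## 7. Automata on arbitrary linear orders: proof of (B)

We recall the automata from [4, 12]. A *run* $\rho$ assigns one of finitely many states to each Dedekind cut of $L$, subject to three rules.

- The states at the two cuts adjacent to a position, together with the letter at that position, form a transition.
- If a cut $d$ is a limit of smaller cuts, then $(\Lambda,\rho(d))$ is a transition, where $\Lambda$ is the set of states occurring cofinally below $d$. We call $\Lambda$ the *limit set* of $\rho$ at $d$.
- The symmetric rule holds at limits of larger cuts.

A run is *accepting* if it has an initial state at the first cut and a final state at the last cut. The model is symmetric under reversal of $L$.

Let $T$ be $L$ together with its cuts, in their natural order. Extend words by a fixed letter at the cuts. With $L$ and the oracle as parameters, the existence of an accepting run is expressible in MSO over $T$. An $L$-oracle-automatic presentation thus gives a monadic presentation over $T$ whose formulas depend only on the automata.

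Take $N,H_2$ from Lemma 5. Put $k=\prod_*(2^{n_*}+1)$, where $n_*$ is the number of states of the automaton for $G_*$. We derive a contradiction from
$$|R|\ge\max\big(H_2,\,H(k,N+1)\big).$$

Take $A$ from Lemma 5, and let $\kappa$ be its cofinality, a regular uncountable cardinal. A *club* is a closed unbounded subset of $\kappa$.

Choose a strictly increasing continuous sequence of cuts $(d_\alpha)_{\alpha\le\kappa}$ whose terms with $\alpha<\kappa$ are cofinal in $A$. By passing to limit indices, assume each $d_\alpha$ is a limit of smaller cuts. These properties persist when we thin the sequence to a club and reindex it.

### Splicing runs

Fix an automaton, a set $\Lambda$ of its states, and $\alpha<\beta\le\kappa$. A *$\Lambda$-piece* on $[\alpha,\beta)$, for a given input, is an assignment $\rho$ of states in $\Lambda$ to the cuts in $[d_\alpha,d_\beta)$ such that:

- it obeys the run rules on this interval, where the rule for reaching $d_\alpha$ from below is replaced by the requirement that $(\Lambda,\rho(d_\alpha))$ be a transition;
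- its limit set at $d_\beta$ is $\Lambda$.

We need two facts about pieces.

**(R1)** *Let $\rho$ be an accepting run with limit set $\Lambda$ at $d_\kappa$. For club many $\alpha$, it has limit set $\Lambda$ at $d_\alpha$ and restricts to a $\Lambda$-piece on $[\alpha,\kappa)$. Also, any $\Lambda$-piece on $[\alpha,\kappa)$ restricts to one on $[\alpha,\beta)$ for club many $\beta$.*

Indeed, the states outside $\Lambda$ occur only boundedly below $d_\kappa$. Each state in $\Lambda$ occurs cofinally below $d_\beta$ for club many $\beta$. Intersect these finitely many clubs.

**(R2)** *Let $D$ be a club, and let $\rho$ be an accepting run with limit set $\Lambda$ at both $d_{\min D}$ and $d_\kappa$. For each pair of consecutive elements $\alpha<\beta$ of $D$, choose a $\Lambda$-piece on $[\alpha,\beta)$ for some input. Substituting all these pieces and their inputs into $\rho$ and its input gives an accepting run.*

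Indeed, the new assignment has limit set $\Lambda$ at every $d_\alpha$ with $\alpha\in D\cup\{\kappa\}$, so the transitions into these cuts are legal. Every other rule is checked within one piece or within an unchanged part of $\rho$.

### Step 1: an automaton recognises a maximal ideal

Take $X=Y$ of size $H(k,N+1)$, obtain $\Omega$ from Lemma 2, and choose codes for it. For each true equation $a*b=c$ in $\Omega$, choose an accepting run on $(\hat a,\hat b,\hat c)$.

Colour $(a,b,c)$ by recording, for each operation $*$, either that $a*b\ne c$ or the limit set at $d_\kappa$ of the chosen run. This uses at most $k$ colours.

By (R1), we can thin the sequence so that each of these finitely many runs has the same limit set $\Lambda$ at all $d_\alpha$, and restricts to a $\Lambda$-piece on every $[\alpha,\alpha+1)$. Here $\Lambda$ depends on the run.

Partition $T$ into the blocks $B_\alpha=[d_\alpha,d_{\alpha+1})$, for $\alpha<\kappa$, and the remainder $B_\bot$. By (R2), the patching map for this partition is a mixer. Lemma 2 gives $X'$ and an ultrafilter $\mathcal U$ on $\kappa\cup\{\bot\}$. By (O) and the smallness of the sets $W_a$,
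$$[\alpha,\kappa)\in\mathcal U\qquad\text{for every }\alpha<\kappa.\tag{4}$$

Call $S\subseteq\kappa$ *null* if $S\notin\mathcal U$. Fix distinct $a,b\in X'$. Let $w_S$ equal $\hat b$ on the blocks indexed by $S$ and $\hat a$ elsewhere. Then the automaton for $G_=$ accepts $(\hat a,w_S)$ exactly when $S$ is null.

From now on, runs and pieces belong to this automaton, and "for $S$" means "for the input $(\hat a,w_S)$". Let $\mathcal L$ be the finite, nonempty family of limit sets at $d_\kappa$ of accepting runs for null sets.

For $\Lambda\in\mathcal L$, let $K_\Lambda$ be the set of $\alpha<\kappa$ with the following property: for every $\gamma\in(\alpha,\kappa)$, there is a $\Lambda$-piece on $[\alpha,\kappa)$ for some set containing $[\alpha,\gamma)$.

### Step 2: some $K_\Lambda$ contains a club

For each $\alpha<\kappa$, choose $g(\alpha)\in(\alpha,\kappa)$ large enough to witness $\alpha\notin K_\Lambda$ for every $\Lambda$ for which this holds. Let $D$ be the club of ordinals closed under $g$. For $\alpha\in D$, write $\alpha'$ for the next element of $D$. Then $g(\alpha)<\alpha'$.

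Suppose no $K_\Lambda$ contains a club. Then every $D\setminus K_\Lambda$ is stationary. By Solovay's theorem [9, Theorem 8.10], every stationary subset of $\kappa$ splits into two stationary sets.

Apply this to each stationary atom of the finite Boolean algebra generated on $D$ by the sets $K_\Lambda$. We obtain a partition $D=D_0\sqcup D_1$ such that every $D_e\setminus K_\Lambda$ is stationary.

The two sets
$$S_e=\bigcup_{\alpha\in D_e}[\alpha,\alpha')\qquad(e=0,1)$$
are disjoint, so one of them is null. Take an accepting run for this $S_e$, with limit set $\Lambda$ at $d_\kappa$. By (R1), it restricts to a $\Lambda$-piece on $[\alpha,\kappa)$ for some $\alpha\in D_e\setminus K_\Lambda$. But $S_e$ contains $[\alpha,g(\alpha))$, contrary to the choice of $g(\alpha)$.

### Step 3: two null sets cover a final segment

Fix $\Lambda\in\mathcal L$ and a club $C\subseteq K_\Lambda$. Fix an accepting run $\rho$ for some null set, with limit set $\Lambda$ at $d_\kappa$. After shrinking $C$, assume that $\rho$ has limit set $\Lambda$ at every $d_\alpha$ with $\alpha\in C$.

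We construct a strictly increasing continuous sequence $(\alpha_\xi)_{\xi<\kappa}$ in $C$ such that:

1. for every $\xi$, there is a $\Lambda$-piece on $[\alpha_\xi,\alpha_{\xi+2})$ for a set containing $[\alpha_\xi,\alpha_{\xi+1})$;
2. if $\xi$ is zero or a limit, there is a $\Lambda$-piece on $[\alpha_\xi,\alpha_{\xi+1})$ for some set.

Start with $\alpha_0=\min C$, and take suprema at limits. If $\xi$ is zero or a limit, use $\alpha_\xi\in K_\Lambda$ to obtain a piece on $[\alpha_\xi,\kappa)$. By (R1), we can truncate it at some $\alpha_{\xi+1}\in C$.

Once $\alpha_\xi$ and $\alpha_{\xi+1}$ are chosen, use $\alpha_\xi\in K_\Lambda$ to obtain a piece for a set containing $[\alpha_\xi,\alpha_{\xi+1})$. Truncate it at some $\alpha_{\xi+2}\in C$ above $\alpha_{\xi+1}$. This completes the construction.

Apply (R2) to $\rho$ along the club $\{\alpha_\xi:\xi\text{ even}\}$, where limit ordinals count as even. We obtain an accepted, hence null, set containing $[\alpha_\xi,\alpha_{\xi+1})$ for every even $\xi$.

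Apply (R2) again along the club $\{\alpha_\xi:\xi\text{ is odd, zero or a limit}\}$. We obtain a null set containing $[\alpha_\xi,\alpha_{\xi+1})$ for every odd $\xi$.

These two null sets cover $[\alpha_0,\kappa)$, contradicting (4). The bound on $|R|$ depends only on the automata. This proves (B) and completes the proof of Theorem 1. ∎
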